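\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title{Modified scattering for the Vlasov-Poisson system without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the repulsive Vlasov-Poisson system in dimension $3$ and data of arbitrary size, we prove strong convergence along logarithmically corrected characteristics, locally in phase space. The mass missed by the limit is exactly the singular part of the distribution of asymptotic velocities. This part lives on a set of dimension at most $2$, and it vanishes for axisymmetric data. For small data and either sign of the force, we prove sharp decay and modified scattering without assuming any derivative.
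\end{abstract}

\section{Introduction}

\subsection{The Vlasov-Poisson system}

We study nonnegative solutions $f(t,x,v)$, with $t\ge0$ and $x,v\in\R^3$, of
\begin{equation}\label{VP}
(\partial_t+v\cdot\nabla_x)f+\kappa E\cdot\nabla_vf=0,\qquad E=G*\rho,\qquad G(x)=\frac{x}{4\pi|x|^3},\qquad \rho=\int f\,dv,
\end{equation}
with $f(0)=f_0$. The force is repulsive for $\kappa=1$ and attractive for $\kappa=-1$. Small solutions decay \cite{BD} and undergo modified scattering \cite{CK}. Ionescu, Pausader, Wang and Widmayer \cite{IPWW} identified the asymptotic dynamic, assuming that $\|x\sqrt{f_0}\|_{L^2}+\|\sqrt{f_0}\|_{H^3}$ is small. Later works treat small Lipschitz data \cite{FOPW}, give full expansions \cite{BVR}, and prove convergence in the topology of the data \cite{Big}.

Large solutions are global \cite{LP,Pfa}, and Flynn, Ouyang, Pausader and Widmayer \cite{FOPW} ask whether they all scatter when $\kappa=1$. This is known for spherically symmetric data \cite{Pan1} and their perturbations \cite{Big}, and under the a priori assumption that $\|E(t)\|_{L^\infty}\lesssim t^{-a}$ for some $a>5/3$ \cite{Pan2}. For general data one has the decay estimates of \cite{IR,Per} and the recent uniform bound on the velocity support \cite{Wang}. To our knowledge, no convergence of the distribution function was known. Here we prove such a convergence with no assumption of smallness, symmetry or decay of the field.

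\subsection{Main results}

We call a global solution \emph{regular} if $0\le f_0\in L^1$, $\rho\in L^\infty_{loc}([0,\infty);L^\infty)$, and $f$ is constant along characteristics. The field is then continuous and log-Lipschitz in $x$, so the characteristic flow consists of measure preserving homeomorphisms. Regular solutions are unique \cite{Loe}. They exist if $f_0\in C^1_c$ \cite{Pfa}, and more generally if $f_0\lesssim\ip{(x,v)}^{-13}$ \cite{LP}.

When the velocity distribution $\int f(t,x,\cdot)dx$ converges weakly to a measure $m_\infty$ as $t\to\infty$, we write $m_\infty=m_{ac}+m_{s}$ for the Lebesgue decomposition of the limit, and we set
\begin{equation}\label{Profile}
E_\infty:=G*m_\infty\in L^1_{loc},\qquad g(t,x,v):=f\big(t,x+tv-\kappa\ln(t)E_\infty(v),v\big).
\end{equation}

\begin{theorem}\label{Large}
Let $\kappa=1$ and let $f$ be a regular solution with $f_0\in L^\infty$ and $|x|^2f_0\in L^1$. Then $m_\infty$ exists, it has the same mass as $f_0$, and the following hold.
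\begin{enumerate}[(i)]
\item There is $f_\infty\in L^1\cap L^\infty$ such that $g(t)\to f_\infty$ in $L^k_{loc}(\R^6)$ for all $1\le k<\infty$.
\item We have
\begin{equation}\label{Defect}
\int f_\infty(x,\cdot)\,dx=m_{ac},\qquad \lim_{t\to\infty}\|g(t)-f_\infty\|_{L^1(\R^6)}=m_s(\R^3).
\end{equation}
The measure $m_s$ is concentrated on a set of Hausdorff dimension at most $2$, and it vanishes on sets of zero Newtonian capacity.
\item If $f_0(Rx,Rv)=f_0(x,v)$ for all rotations $R$ about one axis, then $m_s=0$ and $g(t)\to f_\infty$ in $L^k(\R^6)$ for all $1\le k<\infty$.
\end{enumerate}
\end{theorem}

For small data we use the quantity
\[
\|f_0\|_\ast:=\inf\Big\{\sum_jc_jr_j^{5/2}:\ f_0\le\sum_jc_j\mathbf 1_{B_j}\text{ a.e.},\ c_j\ge0,\ B_j\subset\R^6\text{ balls of radii }r_j\le1\Big\}.
\]

\begin{theorem}\label{Small}
There is $\eps_\ast>0$ such that, for $\kappa=\pm1$ and any $f_0\ge0$ with $\eps:=\|f_0\|_\ast\le\eps_\ast$, there is a unique regular solution, and
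\begin{equation}\label{Decay}
\ip{t}^3\|\rho(t)\|_{L^\infty}+\ip{t}^2\|E(t)\|_{L^\infty}\lesssim\eps.
\end{equation}
If moreover $|x|^\eta f_0\in L^1$ for some $\eta>0$, then $m_\infty$ exists, $g(t)$ converges in $L^1(\R^6)$ to some $f_\infty$, and $m_\infty=\int f_\infty dx$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{Large} does not fully answer the question of \cite{FOPW}. We do not prove that $m_s=0$ for all data, and we do not prove \eqref{Decay} for large data, even axisymmetric ones.

\item By \eqref{Defect}, scattering in $L^1(\R^6)$ is \emph{equivalent} to the absolute continuity of $m_\infty$. For instance, it suffices that $t^3\rho(t,t\,\cdot)$ be bounded in some $L^k$, $k>1$, along one sequence $t\to\infty$.

\item We show that $f_\infty=f_0\circ\Omega$ for a map $\Omega$ under which null sets have null preimages. In particular $f_\infty>0$ a.e.\ whenever $f_0>0$ a.e.

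\item The sign matters in Theorem \ref{Large}: \eqref{Defect} fails for the steady states of the attractive system.

\item We check in Subsection \ref{SecSmall} that
\begin{equation}\label{Embed}
\|f_0\|_\ast\lesssim\min\big\{\|\sqrt{f_0}\|_{H^2}^2,\ \|\ip{x}^4\ip{v}^4f_0\|_{L^\infty}\big\}.
\end{equation}
Thus Theorem \ref{Small} covers the data of \cite{BD,IPWW}, as well as discontinuous or unbounded data. Our topology of convergence is accordingly weaker than in \cite{IPWW}. In \cite{FOPW} the field is already bounded using only weighted norms of the solution, while the scattering statement uses Lipschitz data. Derivative-free asymptotics for radial solutions near a point mass are obtained in \cite{KW}.

\item For the Hartree equation with large data, weak convergence of a phase-corrected profile was proved in \cite{Hir}.
\end{enumerate}
\end{remark}

\subsection{Method}

We work in the pseudo-conformal variables used in \cite{FOPW}. The only a priori information on a large solution is the identity of \cite{IR,Per}, which gives $|x-tv|\lesssim t^{1/2}$ on average. We therefore do not try to bound the field uniformly. We bound its average over a selected set of particles. By duality, this mostly requires information on the selected particles, and very little on those which create the field.

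The first step shows that $|x-tv|$ grows more slowly than any power of $t$ for the particles whose asymptotic velocity is not a point of concentration of $m_\infty$. The tool is an interaction Morawetz estimate, in the spirit of \cite{CKSTT,Moi}, between the selected particles and the whole solution. We localize it to the distance that the selected particles travel. Controlling close encounters through relative velocities goes back to \cite{Pfa}, and a related averaged ``passage lemma'' appears in \cite{Wang}. In the axisymmetric case, the angular momentum confines $x-tv$ to a slab, and this is just enough to treat all the particles.

The second step shows that slow growth implies scattering. In coordinates with a time dependent correction (compare \cite{Big}), the vector field is locally integrable up to $t=\infty$. Strong convergence then follows from a maximal function estimate as in \cite{CDL}.

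Section \ref{Prelim} sets up the variables and the a priori bounds. Section \ref{NAI} contains the first step and the proof of \eqref{Decay}. Section \ref{NAII} contains the second step and concludes.

\section{Notations and preliminary estimates}\label{Prelim}

We label particles by their initial position $a\in\R^6$, and we set $d\nu=f_0\,da$ and $M=\nu(\R^6)$. For a characteristic $(X,V)$ and $t\ge1$, let
\[
s=1/t,\qquad q=X/t,\qquad p=X-tV,\qquad\text{so that }V=q-sp.
\]
Writing a prime for $d/ds$, we have
\begin{equation}\label{Char}
q'=p,\qquad p'=\frac{\kappa}{s}F(s,q),\qquad V'=-\kappa F(s,q),\qquad F(s):=G*\varrho(s),\quad \varrho(s,q):=t^3\rho(t,tq).
\end{equation}
For each $s$, the map $a\mapsto(q,p)$ is a homeomorphism which preserves Lebesgue measure. For a set $A$ of labels, $f_A(s,q,p)$ is the density of the image of $\mathbf 1_A\nu$ under this map, and $\varrho_A=\int f_Adp$. Note that $f_A\le\|f_0\|_{L^\infty}$. Bars refer to a second particle $\bar a$.

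We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Except in Subsection \ref{SecSmall}, implicit constants may depend on the solution and on the set $A$ under study, but never on time.

\subsection{A priori bounds}

\begin{lemma}\label{Apriori}
Under the assumptions of Theorem \ref{Large}, let
\[
K(s):=\frac12\int|p|^2d\nu,\qquad W(s):=\frac1{8\pi}\iint\frac{d\nu\,d\bar\nu}{|q-\bar q|},\qquad e(a):=\int_0^1|p(s)|^2ds.
\]
Then, for $0<s\le1$,
\begin{equation}\label{Energy}
sK(s)+W(s)+\int e\,d\nu\lesssim1,\qquad\|\varrho(s)\|_{L^{5/3}}\lesssim s^{-3/5}.
\end{equation}
For $\nu$-a.e.\ $a$, both $q(s)$ and $V(s)$ converge to the same limit $w(a)$ as $s\to0$, and
\begin{equation}\label{Displ}
|q(s)-w|\le (se)^{1/2},\qquad \sup_{0<s\le1}s|p(s)|<\infty.
\end{equation}
Consequently $m_\infty$ exists and is the image of $\nu$ under $w$. Moreover $\iint|x-y|^{-1}dm_\infty dm_\infty<\infty$.
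\end{lemma}

\begin{proof}
Since $|p(1)|\le|x|+C$, both $K(1)$ and $W(1)$ are finite. On compact subintervals of $(0,1]$ the functions $\varrho$ and $F$ are bounded, and we compute $sK'=\int p\cdot F\,d\nu=-W'$. Hence
\[
sK(s)+W(s)+\int_s^1K=K(1)+W(1).
\]
The standard interpolation inequality $\int\varrho^{5/3}\lesssim\|f_0\|_{L^\infty}^{2/3}K$ completes the proof of \eqref{Energy}. The limit $w$ and the first bound in \eqref{Displ} follow from the Cauchy-Schwarz inequality.

By the Hardy-Littlewood-Sobolev and H\"older inequalities,
\[
\int|F(s,q)|d\nu\lesssim\|\varrho\|_{L^{3/2}}^2\lesssim M^{1/3}\|\varrho\|_{L^{5/3}}^{5/3}\lesssim K(s)\in L^1(0,1).
\]
So $V$ converges a.e.\ by \eqref{Char}, and $sp=q-V$ is bounded. The limit of $V$ is $w$ because $\int|sp|^2d\nu\lesssim s$. The last claim follows from Fatou's lemma.
\end{proof}

\subsection{Measure preserving maps}

\begin{lemma}\label{Compose}
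Let $T_s:\R^6\to\R^6$ preserve Lebesgue measure and converge to $T$ locally in measure. Then $|T^{-1}(B)|\le|B|$ for all Borel sets $B$. Moreover $\phi\circ T_s\to\phi\circ T$ in $L^1_{loc}$ if $\phi\in L^1$, and locally in measure if $\phi$ is only measurable and finite a.e.
\end{lemma}

\begin{proof}
For $\phi\in C_c$ the convergence is clear, and Fatou's lemma gives $\int|\phi|\circ T\le\int|\phi|$. The general statements follow by density and by Lusin's theorem.
\end{proof}

\section{Nonlinear analysis I: growth of the momenta}\label{NAI}

Under the assumptions of Theorem \ref{Large}, define
\[
Z:=\Big\{y\in\R^3:\ \sup_{R>0}R^{-D}m_\infty(B(y,R))=\infty\ \text{ for all }D\in(2,3)\Big\}.
\]
Since $m_\infty$ is finite, Vitali's covering lemma gives $\mathcal H^D(Z)=0$ for all $D>2$. Thus $Z$ has Hausdorff dimension at most $2$.

\begin{proposition}\label{Slow}
Under the assumptions of Theorem \ref{Large}, let $\beta>0$.
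\begin{enumerate}[(a)]
\item For $\nu$-a.e.\ particle with $w\notin Z$, we have $|p(s)|=O(s^{-\beta})$ as $s\to0$.
\item If $f_0$ is axisymmetric, then $\nu\{|p(s)|>s^{-\beta}\}\to0$ as $s\to0$.
\end{enumerate}
\end{proposition}

\subsection{Particles away from $Z$}

We prove (a). Fix $D\in(2,3)$ and let $\epsilon:=(D-2)/8$. Let $0<\beta\le1$, and let $A$ be a set of particles such that, for some $N$,
\begin{equation}\label{SetA}
m_\infty(B(w,R))\le NR^D\ \ \forall R>0,\qquad e\le N,\qquad |p(s)|\le Ns^{-\beta}\ \ \forall s\in(0,1].
\end{equation}
We claim that
\begin{equation}\label{Improve}
|p(s)|=O(s^{-\beta'})\quad\text{a.e.\ on }A,\qquad\text{for every }\beta'>\max\{\beta-\epsilon,0\}.
\end{equation}
This suffices. Indeed, by \eqref{Displ}, countably many sets \eqref{SetA} with $\beta=1$ and $D$ rational cover $\{w\notin Z\}$ up to a null set. For each $D$ we then apply \eqref{Improve} finitely many times, each time exhausting by sets with a uniform constant $N$.

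Let $\sigma$ be a small dyadic number, and set
\[
J:=[\sigma,2\sigma],\qquad P:=\sigma^{-\beta},\qquad r:=\min\{\sigma P,\sqrt\sigma\}.
\]
On $A$ we have $|q(s)-w|\lesssim r$ for $s\in J$. This follows from \eqref{Displ} if $\beta\ge1/2$, and by integrating $p$ otherwise. Hence
\begin{equation}\label{Frostman}
\int_{B(y,R)}\varrho_A(s)\lesssim R^D\qquad\text{for all }y\in\R^3,\ R\ge r,\ s\in J.
\end{equation}

\subsubsection{Removing crowded particles}
Let $n(a)$ be the $\nu$-measure of the set of all $\bar a$ such that $|q(s)-\bar q(s)|\le2\sqrt\sigma$ for some $s\in J$. For a given $\bar a$, the arc $\bar q(J)$ has length at most $(\sigma\bar e)^{1/2}$. If $a\in A$ meets $\bar a$ in the above sense, then $w(a)$ is within $C\sqrt\sigma$ of this arc. So $w(a)$ lies in a union of $C(1+\bar e^{1/2})$ balls of radius $\sqrt\sigma$ which depends only on $\bar a$. By \eqref{SetA} and \eqref{Energy},
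\[
\int_An\,d\nu\lesssim\sigma^{D/2}\int(1+\bar e^{1/2})d\bar\nu\lesssim\sigma^{1+4\epsilon}.
\]
Therefore
\begin{equation}\label{Crowd}
A_\sigma:=\{a\in A:\ n(a)\le\sigma^{1+3\epsilon}\}\qquad\text{satisfies}\qquad\nu(A\setminus A_\sigma)\lesssim\sigma^\epsilon.
\end{equation}
We will estimate the total impulse received by these particles,
\[
\mathcal I:=\int_J\int_{A_\sigma}|F(s,q)|\,d\nu\,\frac{ds}{s}<\infty.
\]
In the double integrals below, $a$ ranges over $A_\sigma$ and $\bar a$ over \emph{all} particles. We write $\xi=q-\bar q$, and $\xi'_\perp$ is the component of $\xi'=p-\bar p$ orthogonal to $\xi$.

\subsubsection{A localized Morawetz estimate}
We show that
\begin{equation}\label{Morawetz}
\mathcal Q:=\int_J\iint_{|\xi|\le r}\frac{|\xi'_\perp|^2}{|\xi|}\,d\nu\,d\bar\nu\,ds\lesssim\sigma^{1+3\epsilon}(P+\mathcal I).
\end{equation}
Let $\psi(x):=|x|\chi(x/r)$ and $\mathcal M(s):=\iint\nabla\psi(\xi)\cdot\xi'\,d\nu\,d\bar\nu$. We have $|\nabla\psi(x)|\lesssim\mathbf 1_{|x|\le2r}$ and
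\begin{equation}\label{Hess}
\nabla^2\psi(\xi)[\xi',\xi']\ge\mathbf 1_{|\xi|\le r}\frac{|\xi'_\perp|^2}{|\xi|}-\frac Cr\mathbf 1_{|\xi|\le2r}|\xi'|^2.
\end{equation}
We differentiate $\mathcal M$ using \eqref{Char} and integrate over $J$. To justify this, replace $|x|$ by $(|x|^2+\eta^2)^{1/2}$ in $\psi$ and use Fatou's lemma as $\eta\to0$. We obtain
\[
\mathcal Q\le\big[\mathcal M\big]_\sigma^{2\sigma}+\frac Cr\int_J\iint_{|\xi|\le2r}(|p|^2+|\bar p|^2)\,ds-\int_J\iint\nabla\psi(\xi)\cdot F(s,q)\frac{ds}{s}+\int_J\iint\nabla\psi(\xi)\cdot F(s,\bar q)\frac{ds}s.
\]
When the integrand depends on $a$, we first integrate in $\bar a$, using \eqref{Crowd} and $r\le\sqrt\sigma$. When it depends on $\bar a$, we first integrate in $a$, using \eqref{Frostman}. With \eqref{Energy} and \eqref{SetA}, the first three terms are bounded respectively by constants times
\[
\sigma^{1+3\epsilon}P+r^D\sigma^{-1/2},\qquad \sigma^{1+3\epsilon}\frac{\min\{\sigma P^2,1\}}{r}+r^{D-1},\qquad\sigma^{1+3\epsilon}\mathcal I.
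\]

The last term has no useful absolute bound, and here we use repulsion. Let $\Phi:=\psi*\varrho_{A_\sigma}(s)$. By \eqref{Hess} and \eqref{Frostman}, $\nabla^2\Phi\ge-Cr^{D-1}$. Since $\nabla\psi$ and $G$ are odd,
\begin{align*}
\iint\nabla\psi(\xi)\cdot F(s,\bar q)\,d\nu\,d\bar\nu&=-\int\nabla\Phi\cdot F\,\varrho\,dx\\
&=-\frac12\iint\big(\nabla\Phi(x)-\nabla\Phi(y)\big)\cdot G(x-y)\varrho(x)\varrho(y)\,dx\,dy\le Cr^{D-1}W(s).
\end{align*}
So the last term is at most $Cr^{D-1}$. Now \eqref{Morawetz} follows from
\[
\min\{\sigma P^2,1\}=r^2/\sigma\le rP,\qquad r^D\sigma^{-1/2}\le r^{D-1}\le\sigma P\cdot\sigma^{(D-2)/2}=\sigma^{1+4\epsilon}P.
\]

\subsubsection{The impulse}
We have $\mathcal I\lesssim\sigma^{-1}\int_J\iint|\xi|^{-2}d\nu\,d\bar\nu\,ds$. Let $\Lambda:=\sigma^{2\epsilon}$, and split this integral into three regions.

Where $|\xi|>r$, we integrate in $a$ first. By \eqref{Frostman}, the contribution is bounded by the dyadic sum $\sum_R\min\{R^{D-2},R^{-2}\}\lesssim1$.

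Where $|\xi|\le r$ and $|\xi||\xi'_\perp|^2\ge\Lambda$, we have $|\xi|^{-2}\le\Lambda^{-1}|\xi'_\perp|^2/|\xi|$. The contribution is $O(\mathcal Q/(\sigma\Lambda))$, which is $O(\sigma^\epsilon(P+\mathcal I))$.

In the remaining region, fix $s$, $\bar a$ and $q$. Then $p$ lies both in a ball of radius $NP$ and in a cylinder of radius $(\Lambda/|\xi|)^{1/2}$. Since $f_A$ is bounded, the contribution is at most a constant times
\[
\int_{|\xi|\le r}\min\Big\{P^3,\frac{P\Lambda}{|\xi|}\Big\}\frac{d\xi}{|\xi|^2}\lesssim P\Lambda\ln(2+P^2/\Lambda)\lesssim\sigma^\epsilon P.
\]

Altogether $\mathcal I\lesssim1+\sigma^\epsilon(P+\mathcal I)$, so that $\mathcal I\lesssim1+\sigma^{\epsilon-\beta}$ for small $\sigma$. By \eqref{Crowd} and Chebyshev's inequality,
\[
\nu\Big\{a\in A:\ \int_J|p'|\,ds>\sigma^{-\beta'}\Big\}\lesssim\sigma^\epsilon+\sigma^{\beta'}+\sigma^{\beta'+\epsilon-\beta}.
\]
This is summable over dyadic $\sigma$, and the Borel-Cantelli lemma gives \eqref{Improve}.\qed

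\subsection{Axisymmetric solutions}

We prove (b), taking the third coordinate axis as the axis of symmetry. By uniqueness the solution is axisymmetric at all times. Hence so is $m_\infty$, and $\ell:=(q\times p)_3$ is constant along characteristics. For $x=(x_\perp,x_3)$, write
\[
\tilde x:=(|x_\perp|,x_3)\in\R^2,\qquad T(y,R):=\{x\in\R^3:|\tilde x-\tilde y|\le R\}.
\]
If $|x_\perp|,|y_\perp|\approx1$ and $\vartheta\in[-\pi,\pi]$ is the angle between $x_\perp$ and $y_\perp$, then
\begin{equation}\label{Angle}
|x-y|\approx|\tilde x-\tilde y|+|\vartheta|.
\end{equation}

As $m_\infty$ has finite energy, it does not charge the axis, and
\[
U_R(y):=\int_{B(y,R)}\frac{dm_\infty(x)}{|x-y|}\to0\qquad\text{as }R\to0,\quad\text{for }m_\infty\text{-a.e. }y.
\]
By Egorov's theorem, it is enough to consider a rotation invariant set $A$ on which $U_R(w)\to0$ uniformly and
\[
|w_\perp|^{-1}+|w|+|\ell|+e+\sup_ss|p(s)|\le N.
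\]
Integrating in $\vartheta$ with \eqref{Angle} gives $U_{\sqrt R}(w)\gtrsim|\ln R|\,m_\infty(T(w,R))$ on $A$ for small $R$. Fix $0<\gamma<1$ and let $R:=s^{\gamma/3}$. Since $|q-w|\lesssim\sqrt s\ll R$ on $A$, we deduce that
\begin{equation}\label{Torus}
\sup_y\int_{T(y,R)}\varrho_A(s)=o\big(|\ln s|^{-1}\big)\qquad\text{as }s\to0.
\end{equation}

Consider the axisymmetric function
\[
u(s,q):=\int\frac{f_A(s,q,p)}{s^{-\gamma}+|p|}\,dp.
\]
For small $s$, the azimuthal component of $p$ has size $|\ell|/|q_\perp|\lesssim1$ on $A$. Thus, for fixed $q$, the function $f_A$ is supported in a slab of bounded width, and $\int_{|p|\le L}|p|^{-1}f_A\,dp\lesssim L$ for all $L>0$. It follows that $u\lesssim L+\varrho_A/L$, and also that $u\lesssim s^{-1}$ because $|p|\le N/s$. Hence
\[
u\lesssim\min\{s^\gamma\varrho_A,\ \varrho_A^{1/2},\ s^{-1}\}.
\]
We use the first bound outside $T(y,R)$. Inside $T(y,R)$ we integrate in $\vartheta$, and then use the third bound for $|\tilde x-\tilde y|\le s^2$ and the second one elsewhere. By the Cauchy-Schwarz inequality and \eqref{Torus},
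\begin{align*}
\int\frac{u(s,x)}{|x-y|^2}dx&\lesssim\frac{s^\gamma}{R^2}+\int_{|\tilde x-\tilde y|\le R}\frac{u(s,\tilde x)}{|\tilde x-\tilde y|}d\tilde x\\
&\lesssim s^{\gamma/3}+s+|\ln s|^{1/2}\Big(\int_{T(y,R)}\varrho_A\Big)^{1/2}=o(1),
\end{align*}
uniformly in $y$. Integrating against $\varrho(s,y)dy$ gives $\int u|F|\,dq=o(1)$. On the other hand, \eqref{Char} shows that
\[
-s\frac{d}{ds}\ln(1+s^\gamma|p|)\le\frac{|F(s,q)|}{s^{-\gamma}+|p|}.
\]
Therefore $\int_A\ln(1+s^\gamma|p(s)|)d\nu=o(|\ln s|)$, and so $\nu(A\cap\{|p(s)|>s^{-2\gamma}\})\to0$. Since $\gamma$ is arbitrary, this proves (b).\qed

\subsection{Small data}\label{SecSmall}

We prove the first part of Theorem \ref{Small}. Here all constants are absolute. Fix a small $\lambda_0>0$. Let $\mathcal K$ be the closed convex set of continuous fields $E$ on $[0,\infty)\times\R^3$ such that, for all $0<r\le1$,
\begin{equation}\label{Class}
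|E(t,x)|\le\lambda_0\ip{t}^{-2},\qquad|E(t,x)-E(t,\bar x)|\le\lambda\ip{t}^{-5/2}(|x-\bar x|+r),\quad\lambda:=\lambda_0(1+|\ln r|).
\end{equation}
Given $E\in\mathcal K$, we transport $f_0$ by the characteristics of $\kappa E$ and call $\rho_E$ the resulting density.

Consider two characteristics which start in the same ball of radius $r\le1$ in $\R^6$ and have the same position at time $T$. The difference $\xi$ of their positions satisfies
\[
|\xi(0)|+|\dot\xi(0)|\le4r,\qquad\xi(T)=0,\qquad|\ddot\xi|\le\lambda\ip{t}^{-5/2}(|\xi|+r).
\]
Gr\"onwall's lemma gives $|\xi(t)|\lesssim e^{C\lambda}r\ip{t}$. Let $S:=\int_0^T(1+t)|\ddot\xi|dt$. Integrating the derivative of $\xi-(1+t)\dot\xi$, and then using Taylor's formula at $T$, we get
\[
(1+T)|\dot\xi(T)|\le4r+S,\qquad\sup_{[0,T]}|\xi|\le4r+2S.
\]
We split the integral $S$ at $t_\ast\ge1$, and use the Gr\"onwall bound before $t_\ast$ and the last bound after $t_\ast$:
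\[
S\lesssim\lambda t_\ast^{1/2}e^{C\lambda}r+\lambda t_\ast^{-1/2}(r+S).
\]
Choosing $t_\ast=1+(C'\lambda)^2$ with $C'$ large, we find $\ip{T}|\dot\xi(T)|\lesssim e^{C''\lambda}r\lesssim r^{5/6}$ if $\lambda_0$ is small enough.

Thus, for each $(T,x)$, the velocities of the characteristics coming from a given ball of radius $r$ form a set of measure $O(r^{5/2}\ip{T}^{-3})$. By the definition of $\|\cdot\|_\ast$,
\[
\|\rho_E(t)\|_{L^1}+\ip{t}^3\|\rho_E(t)\|_{L^\infty}\lesssim\eps.
\]
The usual potential estimates show that $\mathcal TE:=G*\rho_E$ satisfies
\[
|\mathcal TE|\lesssim\eps\ip{t}^{-2},\qquad|\mathcal TE(t,x)-\mathcal TE(t,\bar x)|\lesssim\eps\ip{t}^{-3}|x-\bar x|\ln\Big(2+\frac{\ip{t}}{|x-\bar x|}\Big).
\]
So $\mathcal T$ maps $\mathcal K$ into itself if $\eps\ll\lambda_0$. It is continuous for locally uniform convergence, because log-Lipschitz flows depend continuously on the field. Its image is equicontinuous, because $|\dot X|\le|v|+C$ and $f_0\in L^1$. The Schauder-Tychonoff theorem gives a fixed point, which is a regular solution satisfying \eqref{Decay}.

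Finally we check \eqref{Embed}. The second bound follows by covering $\R^6$ with unit balls. For the first, let $\sqrt{f_0}=\sum_{j\ge0}\mu_j$ be a Littlewood-Paley decomposition, so that $f_0\lesssim\sum_j2^{j/2}\mu_j^2$. For a grid of cubes $Q$ of diameter $2^{-j}$, the Plancherel-P\'olya inequality gives $\sum_Q\sup_Q\mu_j^2\lesssim2^{6j}\|\mu_j\|_{L^2}^2$. Hence $\|f_0\|_\ast\lesssim\sum_j2^{4j}\|\mu_j\|_{L^2}^2$.\qed

\section{Nonlinear analysis II: the asymptotic flow}\label{NAII}

\begin{proposition}\label{Conv}
Let $\kappa=\pm1$ and let $f$ be a regular solution. Assume that $q(s)\to w$ $\nu$-a.e., and that for some $0<\theta\le1/2$,
\begin{equation}\label{Hyp}
\int\min\{1,|q(s)-w|\}d\nu\lesssim s^\theta,\qquad\|\varrho(s)\|_{L^{5/3}}\lesssim s^{-3/5}.
\end{equation}
Let $m_\infty$ be the image of $\nu$ under $w$, and define $g$ by \eqref{Profile}. Then there is a map $\Omega$ with $|\Omega^{-1}(B)|\le|B|$ for all Borel sets $B$, such that $g(t)\to f_\infty:=f_0\circ\Omega$ in $L^1_{loc}$. Moreover, with $\delta:=\theta/1000$,
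\begin{equation}\label{MassBounds}
\int f_\infty\,dx\le m_\infty,\qquad\|f_\infty\|_{L^1}\ge\limsup_{s\to0}\nu\{|p(s)|\le s^{-\delta}\}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: corrected coordinates.} Let $\alpha:=\theta/10\le1/20$, and set
\[
r:=s^\alpha,\qquad G_r:=(1-\chi(\cdot/r))G,\qquad H(s):=G_r*m_\infty.
\]
Then
\begin{equation}\label{HBounds}
|H|\lesssim r^{-2},\qquad|\nabla H|\lesssim r^{-3},\qquad\|H-E_\infty\|_{L^1}+s\|\partial_sH\|_{L^1}+\|F-G_r*\varrho\|_{L^1}\lesssim r,
\end{equation}
and \eqref{Hyp} gives $|G_r*\varrho-H|\lesssim r^{-3}s^\theta\le r$. Define
\[
\Gamma_s(a):=(y,q),\qquad y:=p-\kappa\ln(s)H(s,q).
\]
This is a measure preserving homeomorphism of $\R^6$. The curve $z(s)=\Gamma_s(a)$ solves $z'=b(s,z)$, where
\[
q'=y+\kappa\ln(s)H,\qquad y'=\frac{\kappa}{s}(F-H)-\kappa\ln(s)\big(\partial_sH+q'\cdot\nabla H\big).
\]
On the ball $B_R\subset\R^6$ of radius $R\ge1$ centered at the origin, we obtain
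\[
\|b(s)\|_{L^1(B_R)}\lesssim R^7\ip{\ln s}^2\big(r/s+r^{-5}\big)\lesssim R^7s^{\alpha/2-1}.
\]
So the function $L(a):=\int_0^{s_0}(|b|\mathbf 1_{B_{R+1}})(s,\Gamma_sa)\,ds$ has Lebesgue integral $O(R^7s_0^{\alpha/2})$. If the curve of $a$ visits $B_R$ during $(0,s_0]$ and $L(a)<1$, then it stays in $B_{R+1}$ on all of $(0,s_0]$, and its length is $L(a)$. Hence, for $0<\eta<1$,
\begin{equation}\label{Exit}
\big|\{a:\ (\Gamma_sa)_{0<s\le s_0}\text{ meets }B_R\text{ and has length}>\eta\}\big|\lesssim\eta^{-1}R^7s_0^{\alpha/2}.
\end{equation}

\medskip
\emph{Step 2: $\Gamma_s^{-1}$ converges locally in measure.} Fix $R$; constants in this step depend on it. Let $h(\sigma)$ be a large multiple of the Hardy-Littlewood maximal function of $\nabla F(\sigma)$. Since $F(\sigma)$ is continuous, for all $q,\bar q$ we have
\[
|F(\sigma,q)-F(\sigma,\bar q)|\le|q-\bar q|\big(h(\sigma,q)+h(\sigma,\bar q)\big).
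\]
By \eqref{Hyp} and the Calder\'on-Zygmund inequality, $\|h(\sigma)\|_{L^{5/3}}\lesssim\sigma^{-3/5}$. Therefore
\[
Y(a):=\int_0^{s_0}h(\sigma,q(\sigma))\mathbf 1_{B_{R+1}}(\Gamma_\sigma a)\frac{d\sigma}{\sigma^{1/3}}\qquad\text{satisfies}\qquad\int Y\,da\lesssim s_0^{1/15}.
\]

Let $0<\bar s<s<s_0$ and $z\in B_R$. Set $a:=\Gamma_s^{-1}z$ and $\bar a:=\Gamma_{\bar s}^{-1}z$; both depend on $z$ in a measure preserving way. We apply \eqref{Exit} on $(0,s_0]$ with $\eta=1/2$, and on $(0,s]$ with $\eta=s^{\alpha/4}$. Outside a set of $z$ of measure $O(s_0^{\alpha/4})$, both curves stay in $B_{R+1}$ on $(0,s_0]$, and
\[
Y(a)\le1,\qquad Y(\bar a)\le1,\qquad|\Gamma_s\bar a-z|\le s^{\alpha/4}.
\]
For such $z$, let $\xi=q-\bar q$. Since $q(s)=\bar q(\bar s)$, the bounds \eqref{HBounds} give
\[
|\xi(s)|\le\int_0^s|\bar p|\,d\sigma\lesssim s^{5/6},\qquad|\xi'(s)|\lesssim s^{\alpha/4}+|\ln s|\,s^{5/6-3\alpha}\lesssim s^{\alpha/4}.
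\]
On $[s,s_0]$ we have $|\xi''|\le\sigma^{-1}k(\sigma)|\xi|$ for a function $k$ with $\int k\,\sigma^{-1/3}d\sigma\le2$. Let $\omega(\sigma):=\sup_{[s,\sigma]}|\xi'|$. Then $|\xi(\sigma)|\le|\xi(s)|+\sigma\omega(\sigma)$, so that
\[
\omega(\sigma)\le|\xi'(s)|+2s^{-2/3}|\xi(s)|+\int_s^\sigma k\,\omega.
\]
Gr\"onwall's lemma yields $|\xi(s_0)|+|\xi'(s_0)|\lesssim s^{\alpha/4}$. Since $\Gamma_{s_0}^{-1}$ is uniformly continuous on $B_{R+1}$, we conclude that for each $\eta>0$,
\[
\limsup_{s,\bar s\to0}\big|\{z\in B_R:|\Gamma_s^{-1}z-\Gamma_{\bar s}^{-1}z|>\eta\}\big|\lesssim s_0^{\alpha/4}.
\]
As $s_0$ is arbitrary, $\Gamma_s^{-1}$ converges locally in measure to a map $\Omega$. By Lemma \ref{Compose},
\begin{equation}\label{ConvGamma}
f_0\circ\Gamma_s^{-1}\to f_\infty=f_0\circ\Omega\qquad\text{in }L^1_{loc}.
\end{equation}

\medskip
\emph{Step 3: the logarithmic correction.} Given $(x,v)$, let $p:=x+\kappa\ln(s)E_\infty(v)$ and
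\[
\Theta_s(x,v):=\big(p-\kappa\ln(s)H(s,v+sp),\ v+sp\big).
\]
Then $g(1/s)=f_0\circ\Gamma_s^{-1}\circ\Theta_s$. The map $\Theta_s$ is a composition of shears, so it preserves measure. It converges to the identity locally in measure: indeed $|\ln s|\,\|H-E_\infty\|_{L^1}\to0$, and $|\ln s|\,r^{-3}s|p|\to0$ wherever $E_\infty(v)$ is finite. By Step 2, $\Gamma_s^{-1}\circ\Theta_s-\Omega\circ\Theta_s\to0$ locally in measure, and by Lemma \ref{Compose}, $\Omega\circ\Theta_s\to\Omega$ locally in measure. One more application of Lemma \ref{Compose} gives $g(t)\to f_\infty$ in $L^1_{loc}$.

\medskip
\emph{Step 4: the mass of the limit.} The marginal of $f_0\circ\Gamma_s^{-1}$ in the variable $q$ is $\varrho(s)$, which converges weakly to $m_\infty$. With \eqref{ConvGamma}, this gives the first bound in \eqref{MassBounds}.

For the second, let $s$ be small and $R:=s^{-4\delta}$. From the set $\{|p(s)|\le s^{-\delta}\}$ we remove three families of particles.
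\begin{itemize}
\item Those with $|q(s)|>s^{-\delta}$. Their $\nu$-measure tends to $0$, since $q(s)\to w$.
\item Those with $|H(s,q)|>s^{-3\delta}$. Since $|H|\le|G|*m_\infty\in L^{3/2,\infty}$, their Lebesgue measure is $O(s^{-3\delta}s^{9\delta/2})$.
\item The set in \eqref{Exit} with $s_0=s$ and $\eta=1/2$. Its Lebesgue measure is $O(s^{\alpha/2-28\delta})=O(s^{22\delta})$.
\end{itemize}
Because $f_0\in L^1$, we have removed a set of $\nu$-measure $o(1)$. The remaining particles satisfy $\Gamma_sa\in B_R$, hence $\Gamma_\sigma a\in B_{R+1}$ for all $\sigma\le s$. By \eqref{ConvGamma},
\[
\|f_\infty\|_{L^1}\ge\lim_{\sigma\to0}\nu\{\Gamma_\sigma a\in B_{R+1}\}\ge\nu\{|p(s)|\le s^{-\delta}\}-o(1).\qedhere
\]
\end{proof}

In the setting of Proposition \ref{Conv} we have $g\ge0$ and $\int g=M$. Since $f_\infty\in L^1$, the local convergence implies $\int(f_\infty-g(t))_+\to0$, and therefore
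\begin{equation}\label{Scheffe}
\lim_{t\to\infty}\|g(t)-f_\infty\|_{L^1(\R^6)}=M-\|f_\infty\|_{L^1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Large}]
By Lemma \ref{Apriori}, Proposition \ref{Conv} applies with $\theta=1/2$. This gives (i), since $g$ is bounded.

The first bound in \eqref{MassBounds} implies $\int f_\infty dx\le m_{ac}$. The second one, together with Proposition \ref{Slow}(a) and $|Z|=0$, gives
\[
\|f_\infty\|_{L^1}\ge m_\infty(\R^3\setminus Z)=m_{ac}(\R^3)+m_s(\R^3\setminus Z).
\]
Hence $\int f_\infty dx=m_{ac}$ and $m_s(\R^3\setminus Z)=0$, and \eqref{Scheffe} completes \eqref{Defect}. A measure of finite energy vanishes on sets of zero capacity, so (ii) is proved.

In the axisymmetric case, Proposition \ref{Slow}(b) and \eqref{MassBounds} give $\|f_\infty\|_{L^1}=M$. Now (iii) follows from (ii) and interpolation with $L^\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Small}]
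We may assume that $\eta\le1$. By \eqref{Decay}, $\varrho$ is bounded in $L^1\cap L^\infty$ and $F$ is bounded. For the particle $a=(x,v)$, \eqref{Char} then gives $|p(s)|\lesssim\ip{x}+|\ln s|$. So $q$ and $V$ have a common limit $w$, and $|q(s)-w|\lesssim s^{1/2}\ip{x}$. Thus \eqref{Hyp} holds with $\theta=\eta/2$, and $\nu\{|p(s)|\le s^{-\delta}\}\to M$. We conclude by \eqref{MassBounds} and \eqref{Scheffe}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} C. Bardos and P. Degond, Global existence for the Vlasov-Poisson equation in 3 space variables with small initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{Big} L. Bigorgne, Homeomorphic modified wave operators for the Vlasov-Poisson system, arXiv:2606.06488.
\bibitem{BVR} L. Bigorgne and R. Velozo Ruiz, Late-time asymptotics of small data solutions for the Vlasov-Poisson system, arXiv:2404.05812.
\bibitem{CK} S.-H. Choi and S. Kwon, Modified scattering for the Vlasov-Poisson system, Nonlinearity 29 (2016).
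\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem{CDL} G. Crippa and C. De Lellis, Estimates and regularity results for the DiPerna-Lions flow, J. Reine Angew. Math. 616 (2008).
\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader and K. Widmayer, Scattering map for the Vlasov-Poisson system, arXiv:2101.01390.
\bibitem{Hir} H. Hirata, Large time behavior of solution for Hartree equation with long range interaction, Tokyo J. Math. 18 (1995).
\bibitem{IR} R. Illner and G. Rein, Time decay of the solutions of the Vlasov-Poisson system in the plasma physical case, Math. Methods Appl. Sci. 19 (1996).
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, On the asymptotic behavior of solutions to the Vlasov-Poisson system, arXiv:2005.03617.
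\bibitem{KW} B. Kepka and K. Widmayer, Modified scattering dynamics in the Vlasov-Poisson equation near an attractive point mass, arXiv:2511.04363.
\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, Invent. Math. 105 (1991).
\bibitem{Loe} G. Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density, J. Math. Pures Appl. 86 (2006).
\bibitem{Moi} N. Moini, Kinetic interaction Morawetz and concentration estimates, arXiv:2109.05004.
\bibitem{Pan1} S. Pankavich, Exact large time behavior of spherically-symmetric plasmas, arXiv:2006.11447.
\bibitem{Pan2} S. Pankavich, Asymptotic dynamics of dispersive, collisionless plasmas, arXiv:2106.06912.
\bibitem{Per} B. Perthame, Time decay, propagation of low moments and dispersive effects for kinetic equations, Comm. Partial Differential Equations 21 (1996).
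\bibitem{Pfa} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992).
\bibitem{Wang} Z. Wang, Uniform velocity support for the repulsive Vlasov-Poisson system, arXiv:2611.30914.
\end{thebibliography}

\end{document}
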